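\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bth}{{\boldsymbol\theta}}

\begin{document}

\title[$S$-adic shifts determined by their spectrum]{Constant-length $S$-adic shifts that are determined by their spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ergodic transformation is \emph{spectrally determined} if it is isomorphic to every transformation with a unitarily equivalent Koopman operator. The known examples come from group rotations, by the Halmos--von Neumann theorem, and from Gaussian systems, by the Foia\c{s}--Str\u{a}til\u{a} theorem. We show that constant-length $S$-adic shifts are a third source. Over every infinite odometer we construct a strictly ergodic constant-length $S$-adic shift on $625$ letters, with simple mixed spectrum, which is measurably isomorphic to every ergodic transformation having the same maximal spectral type. The proof combines limits of powers of the Koopman operator with a low-degree test and a direct product test.
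\end{abstract}

\maketitle

\section{Introduction}

Dekking \cite{Dekking} found the eigenvalues of a constant-length substitution shift, and showed that its column number decides whether the spectrum is discrete or mixed. Bustos-Gajardo, Ma\~nibo and Yassawi \cite{BMY} extended much of this theory to torsion-free $S$-adic shifts. When the spectrum is discrete, such results solve the measurable isomorphism problem, because an ergodic system with discrete spectrum is determined by its eigenvalues \cite{HvN}. In this article we ask whether a shift with mixed spectrum can also be recovered from its spectrum.

Call an ergodic transformation \emph{spectrally determined} if it is isomorphic to every measure-preserving transformation with a unitarily equivalent Koopman operator. This property is rare once there is continuous spectrum. For example, reversing some of the blocks that define a binary generalised Morse sequence \cite{Keane} leaves its spectral measure unchanged, but in general changes the system; see Kwiatkowski \cite{Kw1,Kw2}. The classical exception is due to Foia\c{s} and Str\u{a}til\u{a} \cite{FS}, whose theorem implies that Gaussian systems built over Kronecker sets are spectrally determined. It was developed further in \cite{LPT}. To our knowledge, all spectrally determined systems found so far derive from rotations and from Gaussian systems; see the survey \cite{KL}.

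Our main result, Theorem~\ref{thm:main}, gives examples of a different kind. \emph{Every infinite odometer is the Kronecker factor of a constant-length $S$-adic shift, on a fixed finite alphabet, which has mixed spectrum and is spectrally determined.} These shifts are explicit. They have finite rank, and as finite extensions of rotations they have no non-trivial Gaussian factor. They also share with rotations a property that Gaussian--Kronecker systems lack (Remark~\ref{rem:gauss}): the maximal spectral type alone determines them among all ergodic transformations.

The letters of our shifts are the elements of $G=\F_5^4$, and the morphisms are defined by a cubic polynomial. The difficulty is that a spectral measure records only the modulus of a Fourier transform. We recover the phase by comparing the spectral measures attached to different characters of $G$. Any ergodic system with the right spectral type is a $G$-extension of the same odometer (Lemma~\ref{lem:extension}). The characters that correspond to cubes of linear forms then force its cocycle to be a translate of our polynomial (Proposition~\ref{prop:leading}), although the translation may vary from point to point. The characters that correspond to cubics with a double root force each coordinate of this translation to depend on only four digits (Proposition~\ref{prop:charts}). A one-dimensional estimate (Lemma~\ref{lem:staircase}) finishes the proof.

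Two of our tools come from property testing: the low-degree test of Rubinfeld and Sudan \cite{RS}, and a version of the direct product test of Dinur and Steurer \cite{DS}. Their error bounds do not depend on the number of variables, and this lets us control infinitely many scales at once.

Section~\ref{sec:prelim} contains notation and standard facts. In Section~\ref{sec:cubic} we define the shifts, state the main theorem and describe their spectrum. In Section~\ref{sec:extension} we turn the spectral hypothesis into a statement about functions on finite groups. We analyse these functions in Sections~\ref{sec:leading} and~\ref{sec:remainders}, and we complete the proof in Section~\ref{sec:staircase}.

\section{Preliminaries}\label{sec:prelim}

Transformations are invertible and preserve a standard probability measure. We write $\F=\F_5$, $V=\F^2$, $G=\F^4$, and $e(s)=\exp(2\pi\mathrm{i}s/5)$ for $s\in\F$. The spaces of linear forms on $V$ and $G$ are $V^*$ and $G^*$. The symbols $\PP$ and $\E$ refer to normalised Haar measure unless we say otherwise. On a finite abelian group we set $\widehat f(k)=\E f\bar k$ for each character $k$, so that $\|f\|_2^2=\sum_k|\widehat f(k)|^2$.

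\subsection{Odometers and cocycles}
Let $Z=\Z_{(q_i)}=\prod_{i\ge0}\{0,\dots,q_i-1\}$ be an odometer, with addition $+$ performed with carry, and let $p_i=q_0\cdots q_{i-1}$. By grouping digits, we can present any infinite odometer so that
\begin{equation}\label{eq:growth}
q_i\ge25\ \text{ for all $i$},\qquad \sum_i q_i^{-1/2}<\infty .
\end{equation}
Write $z\sim z'$ if $z$ and $z'$ differ in finitely many digits. Outside a countable set, the classes of $\sim$ are the orbits of $z\mapsto z+1$.

A \emph{cocycle} is a measurable $G$-valued function $\alpha(z,z')$, defined for $z\sim z'$, such that $\alpha(z,z')+\alpha(z',z'')=\alpha(z,z'')$. It defines the group extension
\[
T_\alpha(z,g)=(z+1,\,g+\alpha(z,z+1))
\]
on $Z\times G$, with Koopman operator $U_\alpha f=f\circ T_\alpha$. Every $G$-extension of the odometer has this form. A \emph{coboundary} is a cocycle of the form $\xi(z')-\xi(z)$, and two cocycles are \emph{cohomologous} if they differ by a coboundary. The same terms apply to the relation $\sim$ on any product of finite sets. The next lemma is standard; for its second statement compare \cite{MS}.

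\begin{lemma}\label{lem:cocycles}
Let $(K,\oplus)$ be a countable product of finite abelian groups, and let $\Lambda\subset K$ be their direct sum.
\begin{enumerate}
\item If $f\colon K\to G$ satisfies $\PP(f(z\oplus\lambda)\ne f(z))\le\varepsilon$ for all $\lambda\in\Lambda$, then $f$ is constant outside a set of measure at most $\varepsilon$.
\item If a cocycle $\gamma$ on $K$ satisfies $\PP(\gamma(z,z\oplus\lambda)\ne0)\le1/4$ for all $\lambda\in\Lambda$, then it is a coboundary.
\item A cocycle on $Z$ whose restriction to a set of positive measure is a coboundary is itself a coboundary.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Average over $\lambda$ in the first $N$ factors and let $N\to\infty$. This gives $\PP(f(z)\neq f(z'))\le\varepsilon$ for independent $z,z'$, and the claim follows.

(2) Fix $\chi\in G^*$. The operators $R^\lambda h(z)=e(\chi\gamma(z,z\oplus\lambda))h(z\oplus\lambda)$ form a unitary representation of $\Lambda$ with $\operatorname{Re}\langle R^\lambda1,1\rangle\ge1/2$. So the shortest vector $h$ in the closed convex hull of the orbit of $1$ is invariant and non-zero. By ergodicity of $\Lambda$, the function $h^5$ is constant. Hence $h$ is a multiple of $e(-\xi)$ for some $\xi\colon K\to\F$, and $\chi\gamma(z,z')=\xi(z')-\xi(z)$. Apply this to a basis of $G^*$.

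(3) Suppose that $\gamma(z,z')=\xi(z')-\xi(z)$ on $A$. Choose measurably $\pi(z)\in A$ with $\pi(z)\sim z$, and extend $\xi$ by $\xi(z)=\xi(\pi(z))+\gamma(\pi(z),z)$.
\end{proof}

\subsection{$S$-adic shifts and their spectrum}
We follow the conventions of \cite{BMY}. For a directive sequence of morphisms $\bth=(\theta^{(j)})_{j\ge0}$, put $\theta^{[j,k)}=\theta^{(j)}\circ\dots\circ\theta^{(k-1)}$. The shift $X_\bth$ consists of the two-sided sequences each of whose subwords occurs in some $\theta^{[0,k)}(g)$.

For a unitary operator $U$, the spectral measure $\sigma_f$ of a vector $f$ is given by $\int\zeta^n\,d\sigma_f(\zeta)=\langle U^nf,f\rangle$. The \emph{maximal spectral type} is the smallest measure class that dominates every $\sigma_f$. For Koopman operators we take it on the whole of $L^2$. The spectrum is \emph{mixed} if it has both a non-trivial discrete part and a continuous part. For every cocycle $\alpha$, the space $L^2(Z\times G)$ is the orthogonal sum of the $U_\alpha$-invariant subspaces
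\[
H_\chi=\{h(z)\,e(\chi g):h\in L^2(Z)\},\qquad\chi\in G^* .
\]

\subsection{The low-degree test}
For a function on an abelian group, $\partial_hf$ denotes its translate by $h$ minus $f$. We use the following case of the test of Rubinfeld and Sudan \cite{RS}; see also \cite{FrS}.

\begin{theorem}[\cite{RS,FrS}]\label{thm:RS}
For each $\varepsilon>0$ there is $\delta>0$, independent of $m$, with the following property. If $f\colon\F^m\to\F$ satisfies $\partial_h^3f(x)=0$ for a proportion at least $1-\delta$ of the pairs $(x,h)$, then $f$ agrees with a polynomial of degree at most $2$ on a proportion at least $1-\varepsilon$ of $\F^m$.
\end{theorem}

\section{The cubic directive sequence and its spectrum}\label{sec:cubic}

Fix $(q_i)$ satisfying \eqref{eq:growth}. Let $r_i=\lfloor q_i/5\rfloor$, and define the \emph{staircase} $b_i\colon\Z\to\F$ by $b_i(x)=\lfloor x/r_i\rfloor\bmod5$. We call the four digits in positions $4j,\dots,4j+3$ the $j$-th \emph{block}. Its \emph{leading digits} are the two vectors
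\[
B_j=\bigl(b_{4j}(z_{4j}),b_{4j+1}(z_{4j+1})\bigr),\qquad
B_j'=\bigl(b_{4j+2}(z_{4j+2}),b_{4j+3}(z_{4j+3})\bigr)
\]
in $V$. Define maps $P,L_j\colon V\to G$ by
\[
P(u,v)=(u^3,u^2v,uv^2,v^3),\qquad
L_j(u,v)=\begin{cases}(u,0,0,v)&\text{if $j$ is even,}\\(0,u,v,0)&\text{if $j$ is odd,}\end{cases}
\]
and set
\[
\Phi_j(s,s')=P(s+s')+L_js',\qquad \varphi_j(z)=\Phi_j(B_j,B_j').
\]
We name each $\chi\in G^*$ by the binary cubic form $\chi\circ P$. For $\ell\in V^*$, we write $\chi_\ell$ for the element with $\chi_\ell\circ P=\ell^3$.

\begin{definition}[Cubic directive sequence]\label{def:cubic}
Let $Q_j=q_{4j}q_{4j+1}q_{4j+2}q_{4j+3}$. Regard $\varphi_j$ as a function on $\{0,\dots,Q_j-1\}$, by expanding an integer into four digits, least significant first. The \emph{cubic directive sequence} $\bth$ consists of the morphisms on the alphabet $G$ given by
\[
\theta^{(j)}(g)=(g+\varphi_j(0))\,(g+\varphi_j(1))\cdots(g+\varphi_j(Q_j-1)).
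\]
\end{definition}

These morphisms define a generalised Morse sequence over $G$, in the sense of \cite{Keane,Martin}.

\begin{theorem}\label{thm:main}
Let $Z$ be an infinite odometer, presented as in \eqref{eq:growth}, and let $\bth$ be its cubic directive sequence.
\begin{enumerate}
\item The shift $X_\bth$ is minimal and uniquely ergodic. Its Kronecker factor is $Z$, and its spectrum is simple, singular and mixed.
\item Every ergodic transformation with the same maximal spectral type as $X_\bth$ is measurably isomorphic to $X_\bth$.
\end{enumerate}
In particular, $X_\bth$ is spectrally determined.
\end{theorem}

The last assertion follows from (2) because ergodicity is a spectral property.

\begin{example}
Take $q_i=5^{i+2}$. Then $\bth$ is torsion-free in the sense of \cite{BMY}. Its height is trivial by Theorem~\ref{thm:main}(1), and its column number is $625$ because every column is a permutation of $G$. So the only eigenvalues are the $5$-power roots of unity, and the continuous spectrum determines a $625$-point extension of $\Z_5$.
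\end{example}

\begin{remark}\label{rem:gauss}
Statement (2) fails for a Gaussian--Kronecker system $T$. Its maximal spectral type is stable under convolution, so $T\times T$ is ergodic and has the same type. But $T$ has simple spectrum and $T\times T$ does not.
\end{remark}

In the rest of this section we prove (1). We work with the cocycle
\[
\beta(z,z')=\sum_j\bigl(\varphi_j(z')-\varphi_j(z)\bigr).
\]

\subsection{Adding without carry}\label{sec:carry}
Call the digit $z_i$ \emph{regular} if $z_i<5r_i$. A digit is irregular with probability at most $4/q_i$. Identify the regular digits with $\Gamma_i=\Z/5r_i\Z$, and let
\[
K_j=\prod_{i=4j}^{4j+3}\Gamma_i,\qquad K=\prod_jK_j,\qquad \Lambda_n=\bigoplus_{j\ge n}K_j,\qquad\Lambda=\Lambda_0 .
\]
Then $K$ is a subset of $Z$ of positive measure. We write $\oplus$ for the coordinatewise addition in $K$. We extend the action $z\mapsto z\oplus\lambda$ of $\Lambda$ to $Z$ by leaving irregular digits fixed. Each cocycle $\alpha$ gives a unitary representation of $\Lambda$,
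\[
R_\alpha^\lambda f(z,g)=f\bigl(z\oplus\lambda,\,g+\alpha(z,z\oplus\lambda)\bigr).
\]
For $\lambda\in\Lambda$ with digits $0\le\lambda_i<5r_i$, put $[\lambda]=\sum_i\lambda_ip_i$.

Let $\Delta_j=\prod_{i=4j}^{4j+3}r_i\Gamma_i\subset K_j$. We identify $\Delta_j$ with $V\times V$, so that adding $(d,d')\in\Delta_j$ replaces $(B_j,B_j')$ by $(B_j+d,B_j'+d')$.

Call $\alpha$ \emph{summably rigid} if the functions $f$ with $\sum_i\|U_\alpha^{p_i}f-f\|_2<\infty$ are dense in $L^2(Z\times G)$. The cocycle $\beta$ has this property. Indeed, suppose that $f$ depends only on $g$ and on the digits before position $i$. Then $f\circ T_\beta^{p_i}=f$ unless adding $1$ to $z_i$ changes $b_i(z_i)$ or causes a carry, and this has probability at most $6/q_i$.

\begin{lemma}\label{lem:carry}
If $\alpha$ is summably rigid, then for every $f\in L^2(Z\times G)$,
\[
\lim_{n\to\infty}\ \sup_{\lambda\in\Lambda_n}\bigl\|R_\alpha^\lambda f-U_\alpha^{[\lambda]}f\bigr\|_2=0 .
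\]
\end{lemma}

\begin{proof}
We omit the subscript $\alpha$. It suffices to treat a dense set of $f$. Truncation does not increase $\|U^{p_i}f-f\|_2$, so we may assume that these norms are summable and that $f$ is bounded.

Let $\lambda\in\Gamma_i$. If $z_i$ is regular, then $z\oplus\lambda$ equals $z+\lambda p_i$ or $z+(\lambda-5r_i)p_i$. Therefore, for every $m\in\Z$,
\[
\bigl\|(R^\lambda-U^{\lambda p_i})U^mf\bigr\|_2\le\delta_i\coloneqq\|U^{5r_ip_i}f-f\|_2+2\|f\|_\infty(4/q_i)^{1/2}.
\]
Now $5r_ip_i=p_{i+1}-(q_i-5r_i)p_i$ with $0\le q_i-5r_i\le4$, so $\sum_i\delta_i<\infty$. For general $\lambda\in\Lambda_n$, replace the factors of $R^\lambda$ by powers of $U$ one at a time, starting with the factor next to $f$. The total error is at most $\sum_{i\ge4n}\delta_i$.
\end{proof}

\subsection{The spectrum}
For $\chi\neq0$, let $\sigma_\chi$ be the spectral measure of $f_\chi(z,g)=e(\chi g)$ for $U_\beta$. Let $\sigma_0$ represent the maximal spectral type of the odometer.

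\begin{proposition}\label{prop:spectrum}
The transformation $T_\beta$ has the following properties.
\begin{enumerate}
\item For each $a\in G$, some sequence of powers of $U_\beta$ converges strongly to the operator that acts as $e(\chi a)$ on each $H_\chi$.
\item For $\chi\ne0$, the measure $\sigma_\chi$ is continuous and $f_\chi$ is cyclic in $H_\chi$.
\item The measures $\sigma_\chi$, $\chi\in G^*$, are singular and mutually singular.
\item The shift $X_\bth$ is minimal, uniquely ergodic and measurably isomorphic to $T_\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\lambda=(-d,d)\in\Delta_j$. If the digits of the $j$-th block are regular, then $\beta(z,z\oplus\lambda)=L_jd$. So as $j\to\infty$ with fixed parity, $R_\beta^\lambda$ converges strongly to translation of $g$ by $L_jd$. By Lemma~\ref{lem:carry}, so does $U_\beta^{[\lambda]}$. The images of $L_0$ and $L_1$ generate $G$, so (1) follows by taking products.

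(2) Choose $d\in V$ with $\chi P(d)\neq0$. Since $\partial_d^3(\chi P)=6\chi P(d)\ne0$, the function $\partial_d(\chi P)$ is not constant. Thus $\eta=\E\, e(\partial_d(\chi P))$ has modulus less than $1$. Let $f\in H_\chi$ be a unit vector and let $\lambda=(d,0)\in\Delta_j$. Approximating $f$ by cylinder functions gives $\langle R_\beta^\lambda f,f\rangle\to\eta$ as $j\to\infty$. By Lemma~\ref{lem:carry}, $f$ is not an eigenfunction.

Let $f^{(n)}$ be $f_\chi$ times the indicator of $\{z\equiv0\bmod p_{4n}\}$. For $0\le m<p_{4n}$, the function $U_\beta^{-m}f^{(n)}$ is a unimodular constant times $f_\chi$ times the indicator of $\{z\equiv m\bmod p_{4n}\}$. These functions, over all $m$ and $n$, span a dense subspace of $H_\chi$. Also, $f_\chi$ is a non-zero polynomial in $U_\beta^{-1}$ applied to $f^{(n)}$. The spectral measure of $f^{(n)}$ has no atoms, so $f_\chi$ and $f^{(n)}$ generate the same cyclic space. Hence $f_\chi$ is cyclic.

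(3) Summable rigidity gives $U_\beta^{p_i}\to I$, so the spectrum is singular. By (1), for each $a$ there is a sequence $(n_k)$ such that $\zeta^{n_k}\to e(\chi a)$ in $L^2(\sigma_\chi)$ for all $\chi$. This gives mutual singularity.

(4) Let $\chi\ne0$. The function $\chi\Phi_j$ is not constant, and each value of $(B_j,B_j')$ has probability at least $6^{-4}$. So $|\E\, e(\chi\varphi_j)|$ is bounded away from $1$. The average of $e(\chi\,\cdot)$ over the letters of $\theta^{[j,k)}(g)$ has modulus $\prod_{j\le l<k}|\E\, e(\chi\varphi_l)|$. Hence, for each $j$ and $g$, the letter frequencies in this word tend to $1/625$ as $k\to\infty$. This gives primitivity and uniform word frequencies, and so minimality and unique ergodicity \cite[Section~5]{BD}.

The coding $(z,g)\mapsto(g+\beta(z,z+n))_{n\in\Z}$ takes almost every point into $X_\bth$, since each finite window lies in some $\theta^{[0,k)}(g')$. By (2), the $L^2$ space of the resulting factor contains $H_\chi$ for each $\chi\ne0$. It therefore also contains $H_0=\bar f_\chi H_\chi$, and the coding is an isomorphism.
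\end{proof}

This proves Theorem~\ref{thm:main}(1).

\section{Recovering the group extension}\label{sec:extension}

\begin{definition}[Admissible cocycles]
A cocycle $\alpha$ is \emph{admissible} if, for each $\chi\in G^*$, all spectral measures of $U_\alpha$ on $H_\chi$ are absolutely continuous with respect to $\sigma_\chi$.
\end{definition}

Admissibility depends only on the cohomology class. An admissible cocycle is summably rigid. For, if $\chi\ne0$, then the vectors $f\in H_\chi$ with $\sigma_f\le C\sigma_\chi$ for some $C$ are dense, and they satisfy $\|U_\alpha^{p_i}f-f\|_2^2\le C\|U_\beta^{p_i}f_\chi-f_\chi\|_2^2$. In $H_0$ we can use cylinder functions.

\begin{lemma}\label{lem:extension}
An ergodic transformation $T$ with the same maximal spectral type as $T_\beta$ is isomorphic to $T_\alpha$ for some admissible $\alpha$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:spectrum}(3), the $L^2$ space of $T$ is an orthogonal sum of non-zero invariant subspaces $H'_\chi$ with maximal spectral types $\sigma_\chi$. Let $a\in G$, and choose $(n_k)$ with $\zeta^{n_k}\to e(\chi a)$ in each $L^2(\sigma_\chi)$. Then the Koopman operators of $T^{n_k}$ converge strongly to the unitary operator $W_a$ that acts as $e(\chi a)$ on $H_\chi'$. As a strong limit of Koopman operators, $W_a$ is multiplicative on $L^\infty$. So it is induced by a measure-preserving transformation, which commutes with $T$.

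We thus have a faithful action of $G$. The fixed set of each $a\neq0$ is $T$-invariant, hence null, so the action is free. The quotient by $G$ is ergodic and has $L^2$ space $H_0'$. By the Halmos--von Neumann theorem it is isomorphic to the odometer. A measurable section now identifies $T$ with some $T_\alpha$, and $H_\chi'$ with $H_\chi$.
\end{proof}

From now on we fix an admissible cocycle $\alpha$. We must show that it is cohomologous to a translate of $\beta$.

Let $J$ be a finite interval of block indices. Put $K_J=\prod_{j\in J}K_j$, $\Delta_J=\prod_{j\in J}\Delta_j$ and $\varphi_J=\sum_{j\in J}\varphi_j$. Write a point of $K$ as $z=(x,w)$, where $x\in K_J$ and $w$ lists the other blocks. Define
\[
F(x,w)=F_w(x)=\alpha\bigl((0,w),(x,w)\bigr).
\]
For $\alpha=\beta$ this is $\varphi_J(x)$.

We use the following conventions. Probabilities are taken in $K$. We assume that $J\subset[n,\infty)$, and $o(1)$ denotes a quantity that tends to $0$ as $n\to\infty$, \emph{uniformly in $J$ and in any elements of $\Lambda_n$ involved}. We write $f\approx f'$ if $\PP(f\ne f')=o(1)$. We may translate such relations, and combine any bounded number of them.

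\begin{proposition}\label{prop:close}
For each $\chi\in G^*$,
\[
\sum_{k\in\widehat{K_J}}\Bigl|\,\E_w\bigl|\widehat{e(\chi F_w)}(k)\bigr|^2-\bigl|\widehat{e(\chi\varphi_J)}(k)\bigr|^2\Bigr|=o(1).
\]
\end{proposition}

\begin{proof}
For $\gamma\in\{\alpha,\beta\}$ and a unit vector $f$, put $m_{\gamma,f}(k)=\|\E_{\lambda\in K_J}\bar k(\lambda)R_\gamma^\lambda f\|_2$. This is a unit vector in $\ell^2(\widehat{K_J})$, and it is a $1$-Lipschitz function of $f$. Fix $f$. By Parseval's identity and Lemma~\ref{lem:carry}, replacing $R_\gamma^\lambda$ by $U_\gamma^{[\lambda]}$ changes $m_{\gamma,f}$ by $o(1)$ in $\ell^2$. After this replacement, it depends only on the spectral measure of $f$ for $U_\gamma$.

Let $f$ be the normalisation of $\mathbf 1_K(z)e(\chi g)$. Then $m_{\alpha,f}(k)^2=\E_w|\widehat{e(\chi F_w)}(k)|^2$. By admissibility, there is $f'\in H_\chi$ whose spectral measure for $U_\beta$ equals that of $f$ for $U_\alpha$. So $\|m_{\alpha,f}-m_{\beta,f'}\|_{\ell^2}=o(1)$.

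The vector $f'$ is within $o(1)$ of a unit vector $f''=h(z)\mathbf 1_{A}(z)e(\chi g)$, where $h$ depends on the blocks before $n$, and $A$ is the set on which all later digits are regular. For this vector, $m_{\beta,f''}(k)=|\widehat{e(\chi\varphi_J)}(k)|$. Hence $\|m_{\alpha,f}-m_{\beta,f''}\|_{\ell^2}=o(1)$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

For any $\lambda\in\Lambda$ we write $\partial_\lambda F(z)=\alpha(z,z\oplus\lambda)$ and $\partial_\lambda\varphi(z)=\beta(z,z\oplus\lambda)$. These are the usual differences of $F$ and $\varphi_J$ whenever $\lambda\in K_J$. Taking Fourier transforms in Proposition~\ref{prop:close} gives
\begin{equation}\label{eq:corr}
\E\, e(\chi\partial_\lambda F)=\E\, e(\chi\partial_\lambda\varphi)+o(1),\qquad\lambda\in\Lambda_n .
\end{equation}
In particular,
\begin{equation}\label{eq:const}
\chi\partial_\lambda F\approx\chi\partial_\lambda\varphi\quad\text{if $\lambda\in\Lambda_n$ and $\chi\partial_\lambda\varphi$ is constant on $K$.}
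\end{equation}

Let $\mathcal M_\chi\subset L^2(K)$ consist of the functions whose Fourier transform in $x$ vanishes wherever that of $e(\chi\varphi_J)$ does. Proposition~\ref{prop:close} also gives
\begin{equation}\label{eq:support}
\operatorname{dist}\bigl(e(\chi\widetilde F),\mathcal M_\chi\bigr)=o(1)\quad\text{whenever }\widetilde F\approx F .
\end{equation}
To describe $\mathcal M_\chi$, expand $e(\chi P(s))=\sum_{\kappa\in V^*}A_\chi(\kappa)e(\kappa s)$. For $\kappa=(\kappa_j)\in(V^*)^J$, put $A_\chi(\kappa)=\prod_jA_\chi(\kappa_j)$ and $\kappa_j'=\kappa_j+\chi L_j$. With $B=(B_j)_{j\in J}$ and $B'=(B_j')_{j\in J}$, we have
\begin{equation}\label{eq:types}
e(\chi\varphi_J)=\sum_\kappa A_\chi(\kappa)\,e(\kappa\cdot B)\,e(\kappa'\cdot B').
\end{equation}
Say that a function has \emph{type} $\kappa$ if translation by $(d,d')\in\Delta_J$ multiplies it by $e(\kappa\cdot d+\kappa'\cdot d')$. Functions of different types have disjoint Fourier supports. So \eqref{eq:types} shows that each $f\in\mathcal M_\chi$ has two properties.
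\begin{itemize}
\item[(M1)] It is a sum of components of types $\kappa$ with $A_\chi(\kappa)\ne0$.
\item[(M2)] Its component of type $\kappa$ does not depend on the first two digits of block $j$ if $\kappa_j=0$, nor on the last two if $\kappa_j'=0$.
\end{itemize}

\section{The leading digits}\label{sec:leading}

In this section we find how $F$ depends on $B$ and $B'$. We use only the characters $\chi_\ell$. Note that $V^*$ contains six lines, and that the cubes of any four pairwise non-proportional linear forms are a basis of $G^*$, by Vandermonde's determinant.

Let $E_n=\bigoplus_{j\ge n}(V\times\{0\})\subset\bigoplus_{j\ge n}\Delta_j$. For $h\in E_n$ we write $\ell(h)=(\ell(h_j))_j$. The first part of the next proof is the classical differencing argument for linear functional equations, as in \cite{GO}.

\begin{lemma}\label{lem:third}
For $h_1,h_2,h_3\in E_n$ we have $\partial_{h_1}\partial_{h_2}\partial_{h_3}F\approx\partial_{h_1}\partial_{h_2}\partial_{h_3}\varphi$.
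\end{lemma}

\begin{proof}
Put $F_\ell=\chi_\ell F$ and $D=\partial_{h_1}\partial_{h_2}\partial_{h_3}F$. We first show that $D$ is nearly constant. The function $\chi_u\varphi_j$ depends only on digits in even positions, and $\chi_v\varphi_j$ only on digits in odd positions. So \eqref{eq:const} gives the following.
\begin{itemize}
\item[(a)] If $h\in E_n$ and $\ell(h)=0$, then $\partial_hF_\ell\approx0$.
\item[(b)] If $\lambda\in\Lambda_n$ is supported on odd positions, then $\partial_\lambda F_u\approx0$. If it is supported on even positions, then $\partial_\lambda F_v\approx0$.
\end{itemize}
Let $\ell,\ell',\ell_1,\ell_2,\ell_3$ be pairwise non-proportional, and write $\chi_\ell=c\chi_{\ell'}+\sum_mc_m\chi_{\ell_m}$. Choose $h_m'\in E_n$ with $\ell(h_m')=\ell(h_m)$ and $\ell_m(h_m')=0$. By (a),
\[
\chi_\ell D\approx\partial_{h_1'}\partial_{h_2'}\partial_{h_3'}F_\ell\approx c\,\partial_{h_1'}\partial_{h_2'}\partial_{h_3'}F_{\ell'} .
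\]
A relation of this form holds trivially if $\ell'$ is proportional to $\ell$. Take $\ell'=u$, then $\ell'=v$, and apply (b). Since the $\chi_\ell$ span $G^*$, we obtain
\[
\varepsilon_n\coloneqq\sup\{\PP(\partial_\lambda D\neq0):\lambda\in\Lambda_n,\ h_1,h_2,h_3\in E_n\}\longrightarrow0 .
\]

We need the same for all $\lambda\in\Lambda$. Fix $n_0$, and write $\lambda=\lambda'\oplus\lambda''$ with $\lambda'\in K_{[0,n_0)}$ and $\lambda''\in\Lambda_{n_0}$. For $n\ge n_0$ we have $\PP(\partial_{\lambda''}D\ne0)\le\varepsilon_{n_0}$. Also $\partial_{\lambda'}D=\partial_{h_1}\partial_{h_2}\partial_{h_3}(\partial_{\lambda'}F)\approx0$, because $\partial_{\lambda'}F$ is one of finitely many fixed functions, each of which can be approximated by cylinder functions. As $n_0$ is arbitrary, $\sup_{\lambda\in\Lambda}\PP(\partial_\lambda D\ne0)=o(1)$. By Lemma~\ref{lem:cocycles}(1), $D\approx\Theta(h_1,h_2,h_3)$, where $\Theta(h_1,h_2,h_3)\in G$ is the most likely value of $D$.

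For large $n$, the map $\Theta$ is symmetric and trilinear on $E_n$, since $\partial_{h\oplus h'}f(z)=\partial_hf(z\oplus h')+\partial_{h'}f(z)$. The third differences of $\varphi$ along $E_n$ are constant, and they define another such map $\Theta_0$. By polarisation, it remains to show that $\Theta(h,h,h)=\Theta_0(h,h,h)$ when $n$ is large and $h\in E_n$ is supported on at most three blocks.

Every function $f$ satisfies
\[
\partial_{4h}f(z)-2\,\partial_{2h}f(z\oplus h)=\partial_h^3f(z)+\partial_h^3f(z\oplus h).
\]
Hence
\begin{align*}
\E\, e(\chi_\ell\partial_{4h}F)&=e\bigl(2\chi_\ell\Theta(h,h,h)\bigr)\,\E\, e(2\chi_\ell\partial_{2h}F)+o(1),\\
\E\, e(\chi_\ell\partial_{4h}\varphi)&=e\bigl(2\chi_\ell\Theta_0(h,h,h)\bigr)\,\E\, e(2\chi_\ell\partial_{2h}\varphi).
\end{align*}
The last expectation is a product of at most three normalised quadratic Gauss sums, so its modulus is at least $5^{-3/2}$. By \eqref{eq:corr}, the two roots of unity are equal once $n$ is large. This holds for every $\ell$, which proves the lemma.
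\end{proof}

Let $y_j$ be the pair of \emph{remainders} $z_i\bmod r_i$ of the first two digits of block $j$, and let $y_j'$ be the pair for the last two. Put $y=(y_j)_{j\in J}$ and $y'=(y_j')_{j\in J}$. The cosets of $\Delta_J$ in $K$ are indexed by $\omega=(y,y',w)$, and $(B,B')$ are coordinates on each coset.

\begin{proposition}\label{prop:leading}
There are functions $t_j(\omega)\in V$, for $j\in J$, and $c(\omega)\in G$ such that
\[
F\approx\widetilde F\coloneqq\sum_{j\in J}\Phi_j\bigl(B_j+t_j(\omega),B_j'\bigr)+c(\omega).
\]
\end{proposition}

\begin{proof}
Let $\Psi=F-\varphi_J$, and use the coordinates $(s,B')$ on each coset, where $s=B+B'$. By \eqref{eq:const}, $\partial_{(-d,d)}\Psi\approx0$ for $d\in V^J$. By Lemma~\ref{lem:third}, $\partial^3_{(h,0)}\Psi\approx0$ for $h\in V^J$. Now apply Markov's inequality. On all but a proportion $o(1)$ of the cosets, there is a value $B_0'$ such that $\Psi(s,B')=\Psi(s,B_0')$ for all but a proportion $o(1)$ of the pairs $(s,B')$, and such that the coordinates of $\Psi(\cdot,B_0')$ satisfy the hypothesis of Theorem~\ref{thm:RS} with $\delta=o(1)$. Therefore
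\[
F\approx\varphi_J+Q_\omega(s),
\]
where each $Q_\omega\colon V^J\to G$ is a polynomial map of degree at most $2$.

Let $\ell\ne0$, and put $p(s)=\sum_j\ell(s_j)^3+\chi_\ell Q_\omega(s)$. Cubing permutes $\F$, so $A_{\chi_\ell}$ is supported on $\F^\times\ell$. By \eqref{eq:support} and (M1), the squared Fourier coefficients of $e(p)$ outside $(\F^\times\ell)^J$ have sum $o(1)$, on average over $\omega$. After discarding a proportion $o(1)$ of the cosets, this sum is $o(1)$ for each remaining $\omega$ and every $\ell$. Fix such an $\omega$, with $n$ large. We draw two conclusions.

First, if $\ell(h)=0$, then $\partial_hp$ vanishes on most of $V^J$. It is an affine function, so it vanishes identically. Thus $\chi_\ell Q_\omega$ is a polynomial of degree at most $2$ in the variables $\xi_j=\ell(s_j)$.

Second, for each $j$, the average of $e(p)$ over $\xi_j$ has $L^2$ norm $o(1)$. As a function of $\xi_j$ we can write
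\[
p=(\xi_j+t_{\ell,j})^3+m\,\xi_j+m',
\]
where $t_{\ell,j}$ is a constant, $m$ and $m'$ depend only on the other variables, and $m$ is affine. The sum $\sum_{\xi\in\F}e(\xi^3+m\xi)$ vanishes only if $\xi^3+m\xi$ permutes $\F$, and a direct check shows that this happens only for $m=0$. So $m$ vanishes at most points, and hence identically. As this holds for every $j$,
\[
p=\sum_j(\ell(s_j)+t_{\ell,j})^3+\text{constant}.
\]

Finally, take $\ell_i=u+iv$ for $i\in\F$. Since $\sum_i\ell_i^3=0$, we have $\sum_i\chi_{\ell_i}Q_\omega=0$. The quadratic terms give $\sum_it_{\ell_i,j}(u+iv)^2=0$ for each $j$. So the function $i\mapsto t_{\ell_i,j}$ is orthogonal to $1$, $i$ and $i^2$, which means that it is affine. In other words, $t_{\ell_i,j}=\ell_i(t_j)$ for some $t_j\in V$. The $\chi_{\ell_i}$ span $G^*$, so
\[
\sum_jP(s_j)+Q_\omega(s)=\sum_jP(s_j+t_j)+c
\]
for some $c\in G$. On the discarded cosets we set $t_j=0$ and $c=0$.
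\end{proof}

\section{The remainders and the direct product test}\label{sec:remainders}

So far, each $t_j$ may depend on the remainders in all blocks. We remove this dependence with a direct product test. Results of this kind are due to Dinur and Steurer \cite{DS}, and decoding by the most likely value is analysed in \cite{DFH}. We include a proof of the version that we need, in the spirit of \cite{FKN}.

Fix $0<\rho<1$ and put $\rho'=1-\rho$. Let $y=(y_j)_{j\in J}$ be independent random variables with finitely many values. Let $D\subset J$ contain each index independently with probability $\rho$, and obtain $\tilde y$ from $y$ by resampling the coordinates in $D$. The associated Markov operator is self-adjoint, and its eigenvalues on functions of mean zero are positive powers of $\rho'$. So for every set $A$,
\begin{equation}\label{eq:gap}
\PP(y\in A,\ \tilde y\in A)\le\rho'\,\PP(A)+\rho\,\PP(A)^2 .
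\end{equation}
Summing over the level sets of a function $c$ gives, for an independent copy $\bar y$ of $y$,
\begin{equation}\label{eq:gap2}
\PP\bigl(c(y)\neq c(\tilde y)\bigr)\ge\rho\,\PP\bigl(c(y)\ne c(\bar y)\bigr).
\end{equation}

\begin{lemma}\label{lem:product}
There is $C=C(\rho)$ with the following property. Let $t_j(y)\in V$, for $j\in J$, be functions such that
\[
\PP\bigl(t_j(y)=t_j(\tilde y)\text{ for all }j\notin D\bigr)\ge1-\delta .
\]
Then there are functions $t_j^*$ such that $\PP\bigl(t_j(y)=t_j^*(y_j)\text{ for all }j\in J\bigr)\ge1-C\delta$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Let $t_j^*(y_j)$ be a most likely value of $t_j(y)$ given $y_j$, and let $M(y)=\{j:t_j(y)\neq t_j^*(y_j)\}$. With probability at least $1-\delta$,
\begin{equation}\label{eq:M}
M(y)\setminus D=M(\tilde y)\setminus D .
\end{equation}
Conditioning on $y_j$ and on $j\notin D$, and applying \eqref{eq:gap2} to $t_j$, we find that
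\begin{equation}\label{eq:single}
\rho\rho'\,\PP(j\in M(y))\le\delta .
\end{equation}

Fix $I\subset J$ and let $N(y)=|M(y)\cap I|$. Put $a_1=\PP(N=1)$, $a_2=\PP(N\ge2)$ and $a=a_1+a_2$. If $M(y)\cap I\not\subset D$ and \eqref{eq:M} holds, then $N(y)$ and $N(\tilde y)$ are both positive. By \eqref{eq:gap},
\[
\rho'a_1+(1-\rho^2)a_2-\delta\le\rho'a+\rho a^2 ,
\]
and so $\rho\rho'a_2\le\delta+a^2$.

Next let $A_j=\{y:M(y)\cap I=\{j\}\}$. If $y\in A_j$ and $j\notin D$, then $\tilde y\in A_j$, unless \eqref{eq:M} fails or $N(\tilde y)\ge2$. Also $\PP(A_j\mid y_j)\le1-1/25$, by the choice of $t_j^*$. Applying \eqref{eq:gap} conditionally on $y_j$, we get
\[
\rho'a_1-\delta-a_2\le\sum_j\PP(y\in A_j,\ \tilde y\in A_j,\ j\notin D)\le\rho'(1-\rho/25)\,a_1 ,
\]
and so $\rho\rho'a_1\le25(\delta+a_2)$.

Together these bounds give $a\le C_1(\delta+a^2)$, with $C_1=C_1(\rho)$. Thus either $a\le2C_1\delta$ or $a>1/(2C_1)$. The first case holds for $I=\varnothing$. By \eqref{eq:single}, adding one index to $I$ increases $a$ by at most $\delta/(\rho\rho')$. For small $\delta$, the first case therefore persists up to $I=J$.
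\end{proof}

\begin{definition}[Charts]
A \emph{chart} for block $j$ is a map $\tau_j\colon K_j\to V\times V$ such that $\tau_j(x\oplus\delta)=\tau_j(x)+\delta$ for all $\delta\in\Delta_j$. The \emph{standard chart} is $(B_j,B_j')$. We extend a chart to blocks with an irregular digit by letting it equal $(B_j,B_j')$ there. A sequence of charts $\tau=(\tau_j)_{j\ge0}$ defines the cocycle
\[
\beta^\tau(z,z')=\sum_j\bigl(\Phi_j(\tau_j(z'))-\Phi_j(\tau_j(z))\bigr).
\]
\end{definition}

We now use the four characters
\begin{equation}\label{eq:basis}
u^2v,\qquad u^2(u+v),\qquad v^2u,\qquad v^2(u+v),
\end{equation}
which form a basis of $G^*$. Each has the form $\chi=\ell^2\ell'$, with $\ell$ and $\ell'$ independent, and each satisfies $\chi L_j\in\F\ell$ for all $j$. Taking $\ell$ and $\ell'$ as coordinates on $V$, we find that $A_\chi(a\ell+b\ell')=\frac15\sum_{\xi^2=b}e(-a\xi)$. In particular,
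\begin{equation}\label{eq:A}
A_\chi(\kappa)=1/5\ \text{ for }\kappa\in\F\ell,\qquad A_\chi(\ell')=2/5 .
\end{equation}

\begin{proposition}\label{prop:charts}
There are charts $\tau_{j,w}$, for $j\in J$, and constants $c_w\in G$ such that
\[
F(x,w)\approx c_w+\sum_{j\in J}\Phi_j(\tau_{j,w}(x_j)).
\]
\end{proposition}

\begin{proof}
Let $\widetilde F$, $t=(t_j)$ and $c$ be as in Proposition~\ref{prop:leading}, and let $\chi$ belong to \eqref{eq:basis}. The component of type $\kappa$ of $e(\chi\widetilde F)$ is
\[
A_\chi(\kappa)\,e(\kappa\cdot B)\,e(\kappa'\cdot B')\,e\bigl(\kappa\cdot t(\omega)+\chi c(\omega)\bigr).
\]
Choose $\kappa$ at random with law $|A_\chi(\kappa)|^2$, and let $D=\{j:\kappa_j=0\}$. By \eqref{eq:A}, $D$ contains each index independently with probability $\rho=1/25$. Resample $y$ on $D$ to get $\tilde y$, and let $\tilde t$ and $\tilde c$ be the values of $t$ and $c$ at $(\tilde y,y',w)$.

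By \eqref{eq:support} and (M2), the squared distance from $e(\kappa\cdot t+\chi c)$ to its average over $(y_j)_{j\in D}$ has expectation $o(1)$. Therefore
\begin{equation}\label{eq:test}
\kappa\cdot(t-\tilde t)+\chi(c-\tilde c)=0\quad\text{with probability }1-o(1).
\end{equation}
Condition on $D$, $\omega$ and $\tilde y$. The $\kappa_j$ with $j\notin D$ remain independent, and each takes each of the values $\ell$, $2\ell$, $\ell'$ with probability at least $1/25$. These three forms cannot agree at a non-zero vector. So if $t_j\ne\tilde t_j$ for some $j\notin D$, then the equation in \eqref{eq:test} fails with conditional probability at least $1/25$. It follows that, with probability $1-o(1)$, we have $t=\tilde t$ outside $D$, and then also $\chi c=\chi\tilde c$. The law of $D$ is the same for the four characters. We conclude that, with probability $1-o(1)$,
\begin{itemize}
\item[(i)] resampling $y$ on $D$ changes neither $c$ nor $(t_j)_{j\notin D}$.
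\end{itemize}

Put $Lt=\sum_jL_jt_j$, so that $\kappa\cdot t+\chi c=\kappa'\cdot t+\chi(c-Lt)$. Since $\chi L_j\in\F\ell$, the form $\kappa_j'$ vanishes with probability $1/25$. It takes each of the values $\ell$, $2\ell$, $\ell'+\chi L_j$ with probability at least $1/25$. So the same argument applies with $D=\{j:\kappa_j'=0\}$, and shows that, with probability $1-o(1)$,
\begin{itemize}
\item[(ii)] resampling $y'$ on $D$ changes neither $c-Lt$ nor $(t_j)_{j\notin D}$.
\end{itemize}

Statements (i) and (ii) involve only the law of $D$, so we may use the same $D$ in both. By Markov's inequality, they hold conditionally on $w$, outside a set of $w$ of measure $o(1)$. Fix $w$ outside this set and drop it from the notation. Resampling first $y$ and then $y'$, we see that Lemma~\ref{lem:product} applies to the variables $(y_j,y_j')$. Hence, with probability $1-o(1)$, we have $t_j=t_j^*(y_j,y_j')$ for all $j\in J$.

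Let $(\bar y,\bar y')$ be an independent copy of $(y,y')$. By (i), (ii) and \eqref{eq:gap2}, with probability $1-o(1)$,
\[
c(y,y')=c(\bar y,y')=(c-Lt)(\bar y,\bar y')+\sum_jL_jt_j^*(\bar y_j,y_j').
\]
Fix a value of $(\bar y,\bar y')$ for which this holds with probability $1-o(1)$ over $(y,y')$. Put $c_w=(c-Lt)(\bar y,\bar y')$ and
\[
\tau_{j,w}=\bigl(B_j+t_j^*(y_j,y_j')-t_j^*(\bar y_j,y_j'),\ \ B_j'+t_j^*(\bar y_j,y_j')\bigr).
\]
These are charts, and $\widetilde F=c_w+\sum_j\Phi_j(\tau_{j,w})$ with probability $1-o(1)$. For the excluded $w$ we take the standard charts and $c_w=0$.
\end{proof}

\begin{corollary}\label{cor:product}
Every admissible cocycle is cohomologous to $\beta^\tau$ for some sequence of charts $\tau$.
\end{corollary}

\begin{proof}
Let $\varepsilon=1/20$. Fix $n$ so that the error probability in Proposition~\ref{prop:charts} is at most $\varepsilon$ for every $J=[n,N)$. Write $\alpha_\lambda(z)=\alpha(z,z\oplus\lambda)$, and likewise for $\beta^\tau$. Let $\zeta\in K_{[0,n)}$ denote the first $n$ blocks of $z$.

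Let $M>n$. Choose $N\ge M$ so large that the finitely many functions $\alpha_\lambda$, for $\lambda\in K_{[n,M)}$, agree with functions $\alpha_\lambda'$ of the first $N$ blocks, outside a common set $\Omega$ with $\PP(\Omega\mid\zeta)\le\varepsilon$ for all $\zeta$. Apply Proposition~\ref{prop:charts} with $J=[n,N)$, and let $\varepsilon(w)$ be its error probability given $w$. Choose $w$ with $\varepsilon(w)+\PP(\Omega\mid w)\le2\varepsilon$. This $w$ determines a value of $\zeta$ and charts $\tau_j=\tau_{j,w}$.

Let $\lambda\in K_{[n,M)}$. Given $w$, the event $\alpha_\lambda'\ne\beta_\lambda^\tau$ has probability at most $2\varepsilon(w)+\PP(\Omega\mid w)\le4\varepsilon$. This event depends only on the first $N$ blocks, so
\begin{equation}\label{eq:quarter}
\PP(\alpha_\lambda\neq\beta_\lambda^\tau\mid\zeta)\le5\varepsilon=1/4 .
\end{equation}

There are finitely many choices for $\zeta$ and for each chart. Letting $M\to\infty$ and using a diagonal argument, we get one $\zeta$ and one sequence $(\tau_j)_{j\ge n}$ such that \eqref{eq:quarter} holds for all $\lambda\in\Lambda_n$. Take standard charts for $j<n$. By Lemma~\ref{lem:cocycles}(2), $\alpha-\beta^\tau$ is a coboundary on $\{\zeta\}\times\prod_{j\ge n}K_j$. By Lemma~\ref{lem:cocycles}(3), it is a coboundary on $Z$.
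\end{proof}

\section{Staircases and spectral determination}\label{sec:staircase}

It remains to show that the charts are close to translates of the standard ones. The errors must be summable, so it matters that the next bound is linear in $H^2$.

\begin{lemma}\label{lem:staircase}
Let $W$ be a finite abelian group, and let $\tau\colon(\Z/5r\Z)\times W\to\F$ satisfy $\tau(x+r,w)=\tau(x,w)+1$. Let $b(x,w)=b(x)=\lfloor x/r\rfloor\bmod5$, and put
\[
H=\bigl\|\,|\widehat{e(\tau)}|-|\widehat{e(b)}|\,\bigr\|_{\ell^2}.
\]
Then there is $s$ such that $\PP(\tau(x,w)\ne b(x+s))\le C(H^2+1/r)$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $h=\lfloor400rH^2\rfloor+1$ and $\eta=h/r$, so that $400H^2\le\eta\le400H^2+1/r$. We may assume that $\eta\le1/10$.

Let $\lambda=(h',w')$ with $0\le h'\le h$ and $w'\in W$. The norm $\|\partial_\lambda f\|_2$ is the $\ell^2$ norm of $(k(\lambda)-1)|\widehat f(k)|$. Hence
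\[
\|\partial_\lambda e(\tau)\|_2\le\|\partial_\lambda e(b)\|_2+2H\le|1-e(1)|\sqrt\eta+\sqrt\eta/10 .
\]
Distinct fifth roots of unity are at distance at least $|1-e(1)|>1$. Therefore
\begin{equation}\label{eq:jumps}
\PP(\partial_\lambda\tau\ne0)\le1.21\,\eta .
\end{equation}

Let $M=\lceil r/h\rceil$, so that $M\eta\le1.1$. For a random point $(x,w)$, read $\tau(\cdot,w)$ along
\[
x,\ x+h,\ \dots,\ x+(M-1)h,\ x+r .
\]
The value changes at least once, and by \eqref{eq:jumps} the expected number of changes is less than $1.34$. So there is exactly one change with probability at least $0.66$.

Next consider the proportion of the triples $(m,h',w')$, with $0\le m<M$, $0\le h'<h$ and $w'\in W$, for which
\[
\tau(x+mh+h',w+w')\ne\tau(x+mh,w).
\]
Its expectation is at most $1.21\,\eta$, so it exceeds $3\eta$ with probability less than $0.41$. Fix $(x,w)$ for which there is exactly one change and this proportion is at most $3\eta$.

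The single change is an increase by $1$. So there is $s$ with $\tau(x+mh,w)=b(x+mh+s)$ for $0\le m<M$. The function $b(\cdot+s)$ jumps at most once inside $[x,x+r)$. It follows that $\tau$ and $b(\cdot+s)$ differ on a proportion at most $3.3\,\eta+\eta$ of $[x,x+r)\times W$. Their difference is invariant under translation by $r$, so the same bound holds on the whole group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
By Proposition~\ref{prop:spectrum}(4), Lemma~\ref{lem:extension} and Corollary~\ref{cor:product}, it suffices to show that $T_{\beta^\tau}$ is isomorphic to $T_\beta$ whenever $\beta^\tau$ is admissible.

Fix $\chi\in G^*$, and define probability measures on $\widehat{K_j}$ by
\[
\mu_j=\bigl|\widehat{e(\chi\Phi_j\circ\tau_j)}\bigr|^2,\qquad\nu_j=\bigl|\widehat{e(\chi\varphi_j)}\bigr|^2 .
\]
Proposition~\ref{prop:close}, applied to $\beta^\tau$, says that $\bigotimes_{j\in J}\mu_j$ and $\bigotimes_{j\in J}\nu_j$ are $o(1)$ apart in $\ell^1$. We argue as in Kakutani's theorem \cite{Kak}. The affinity of two probability measures,
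\[
\sum_k\sqrt{\mu(k)\nu(k)}=1-\tfrac12\|\sqrt\mu-\sqrt\nu\|_{\ell^2}^2\ge1-\tfrac12\|\mu-\nu\|_{\ell^1},
\]
is multiplicative under products. Therefore
\begin{equation}\label{eq:kakutani}
\sum_j\|\sqrt{\mu_j}-\sqrt{\nu_j}\|_{\ell^2}^2<\infty .
\end{equation}

Write $\tau^{(4j)},\dots,\tau^{(4j+3)}$ for the four $\F$-valued coordinates of $\tau_j$. Formula \eqref{eq:types}, for the single block $j$, remains a decomposition into types when we replace the standard chart by $\tau_j$. Take $\chi=u^2(u+v)$, so that $\chi L_j=u$. By \eqref{eq:A}, the components of types $-u$ and $0$ are
\[
\tfrac15e(-\tau^{(4j)})\qquad\text{and}\qquad\tfrac15e(\tau^{(4j+2)}).
\]
The character $v^2(u+v)$ gives the other two coordinates in the same way. Restricting \eqref{eq:kakutani} to the frequencies of these types, we obtain
\[
\sum_i\bigl\|\,|\widehat{e(\tau^{(i)})}|-|\widehat{e(b_i)}|\,\bigr\|_{\ell^2}^2<\infty .
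\]

Apply Lemma~\ref{lem:staircase} to each $\tau^{(i)}$, with $W$ the product of the other three factors of its block. This gives digits $0\le s_i<5r_i$ such that $\sum_i\PP(\tau^{(i)}(z)\neq b_i(z_i+s_i))<\infty$. By \eqref{eq:growth}, the sum also converges when probabilities are taken in $Z$.

Let $s=(s_i)\in Z$. Modulo $5r_i$, the $i$-th digit of $z+s$ differs from $z_i+s_i$ by at most $4$. So the values of $b_i$ at these two integers differ with probability $O(1/q_i)$. By the Borel--Cantelli lemma, the sum
\[
\xi(z)=\sum_j\bigl(\Phi_j(\tau_j(z))-\varphi_j(z+s)\bigr)
\]
has finitely many non-zero terms for almost every $z$. We then have
\[
\beta^\tau(z,z+1)=\beta(z+s,z+s+1)+\xi(z+1)-\xi(z).
\]
Hence $(z,g)\mapsto(z+s,\,g-\xi(z))$ is an isomorphism from $T_{\beta^\tau}$ to $T_\beta$.
\end{proof}

We close with two questions that our method does not answer. The growth condition \eqref{eq:growth} is used both in Lemma~\ref{lem:carry} and in the last step. Can a shift with mixed spectrum be spectrally determined if it is generated by a single substitution, or by morphisms of bounded length? The odometer factor is used to supply coordinates on the unknown system. Is there a weakly mixing transformation that is determined, among ergodic transformations, by its maximal spectral type?

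\end{document}
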